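\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\F{{\mathbb F}}
\def\Sym{{\mathcal S}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\Id{{\bf I}}
\def\tr{{\rm tr}\,}
\def\HS{{\rm HS}}
\def\ee{{\bf e}}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem*{theoA}{Theorem~A}
\newtheorem*{theoB}{Theorem~B}
\newtheorem*{theoC}{Theorem~C}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{How small can the autocorrelations of a binary sequence be?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The largest aperiodic autocorrelation of a typical sequence of $N$ signs is of order $\sqrt{N\ln N}$. We show that for every $N$ there is a sequence for which it is $o(\sqrt N)$. This answers the question whether a peak sidelobe level $O(\sqrt N)$ is attainable, and disproves the conjecture that $\sqrt N$ is the optimal order. We also prove that the minimum of the Mauduit--S\'ark\"ozy correlation measure of order two, which involves the autocorrelations over all windows, has order exactly $\sqrt N$. The proofs adapt to quadratic constraints the multiscale correction procedure which Tikhomirov and Youssef used for the convex hull of the Brownian motion.
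\end{abstract}

\section{Introduction}

This paper is concerned with sequences of signs which are almost orthogonal to all of their translates. The {\it aperiodic autocorrelations} of a vector $x\in\R^N$ are
$$A_u(x):=\sum_{t=1}^{N-u}x_tx_{t+u},\qquad 1\le u<N,$$
and $\max_u|A_u(x)|$ is its {\it peak sidelobe level}. Let $\mu(N)$ be the smallest peak sidelobe level of a vector in $\{-1,1\}^N$. The problem of estimating $\mu(N)$ comes from radar and synchronization; see \cite{JY} and the survey \cite{S16}.

Moon and Moser \cite{MM} proved in 1968 that $\mu(N)=O(\sqrt{N\ln N})$ by taking $x$ at random. A random sequence cannot do better, since its peak sidelobe level is asymptotic to $\sqrt{2N\ln N}$ \cite{ALS,S14}. Schmidt \cite{S12} gave an explicit sequence with level at most $\sqrt{2N\ln(2N)}$, and Mercer \cite{Me} improved the lower order terms. All upper bounds known to us have the order obtained by Moon and Moser. On the other hand, heuristic arguments of Ein-Dor, Kanter and Kinzel \cite{EKK} led to the conjecture that $\mu(N)/\sqrt N$ tends to a positive constant, approximately $0.435$. Thus, the problem is the following:

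\medskip
Is it true that $\mu(N)=O(\sqrt N)$? If so, is $\sqrt N$ the correct order?
\medskip

Our first main theorem answers both questions.

\begin{theoA}
For every $\varepsilon>0$ there is $N_0$ such that for any $N\ge N_0$ some $x\in\{-1,1\}^N$ satisfies
$$\max_{1\le u<N}|A_u(x)|\le\varepsilon\sqrt N.$$
\end{theoA}

\begin{rem}
The periodic autocorrelations of $x$ equal $A_u(x)+A_{N-u}(x)$, so they are $o(\sqrt N)$ as well. We obtain no explicit rate in Theorem~A, and we do not determine the true order of $\mu(N)$.
\end{rem}

Our second result concerns a more demanding quantity. The {\it correlation measure of order two}, introduced by Mauduit and S\'ark\"ozy \cite{MS}, is
$${\mathcal C}_2(x):=\max_{1\le u<N}\;\max_{1\le a\le b\le N-u}\Bigl|\sum_{t=a}^b x_tx_{t+u}\Bigr|.$$
The study of its minimal value was initiated in \cite{CMS}. Alon, Kohayakawa, Mauduit, Moreira and R\"odl showed that ${\mathcal C}_2(x)\ge\sqrt{\lfloor N/3\rfloor/2}$ for every $x\in\{-1,1\}^N$ \cite{A06}, and that the typical order is $\sqrt{N\ln N}$ \cite{A07}. We prove that their lower bound is sharp up to a constant.

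\begin{theoB}
There is a universal constant $C$ such that for every $N\ge2$ some $x\in\{-1,1\}^N$ satisfies ${\mathcal C}_2(x)\le C\sqrt N$.
\end{theoB}

The additive structure of the integers plays no role in Theorem~B. It is a special case of the following statement.

\begin{theoC}
There is a universal constant $C$ with the following property. Consider at most $N$ pairwise edge-disjoint graphs on the vertex set $\{1,\dots,N\}$, each of maximal degree at most two, and each with a linear order on its edges. Then there is $x\in\{-1,1\}^N$ such that
$$\Bigl|\sum_{\{s,t\}\in I}x_sx_t\Bigr|\le C\sqrt N$$
for every set $I$ of consecutive edges of any of the graphs.
\end{theoC}

\begin{rem}
For example, every group of order $N$ carries a function $x$ with values $\pm1$ such that $|\sum_h x(h)x(gh)|\le 2C\sqrt N$ for all $g\ne1$.
\end{rem}

Let us describe where the method comes from. Tikhomirov and Youssef \cite[Theorem~B]{TY} proved that with high probability the Brownian motion in $\R^n$ stays in a half-space bounded by a hyperplane through the origin for all times in $[1,2^{cn}]$. A union bound loses a logarithm in that problem. Their idea is to accept a candidate which violates a few constraints, to record the size of each violation on a dyadic hierarchy of time scales, and to cancel the violations by a small perturbation built from fresh randomness. The perturbation creates new violations, but these are much smaller, so the procedure can be repeated with summable tolerances. A related multistage scheme was used earlier by Kim and Roche \cite{KR}.

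We follow the same plan. Our constraints are quadratic, so neither the linear perturbations of \cite{TY} nor Spencer's theorem \cite{Sp} apply directly. Instead, we encode the violations in a matrix $W$ and cancel them through the {\it covariance} of the perturbation. This is possible when the operator norm of $W$ is small. The obvious choice of $W$ again loses a logarithm, and we remove it by an inner iteration which truncates alternately the violations and the eigenvalues. Iterated truncations of this kind go back to de Leeuw, Kahane and Katznelson \cite{LKK}.

For Theorems~B and~C the procedure starts from a random sequence. For Theorem~A it starts from a vector in $[-1,1]^N$ with almost maximal length and an almost flat Fourier transform (Lemma~\ref{flat}). We claim no novelty for that lemma. To the best of our recollection, the statement and its construction come from a 2026 preprint of OpenAI on the maxima of real Littlewood polynomials. As this attribution is from memory, we include a full proof. Flatness by itself gives $\sum_uA_u^2=o(N^2)$, which bounds an individual autocorrelation only by $o(N)$.

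Section~\ref{s-prel} collects notation and standard inequalities. The inner iteration is carried out in Section~\ref{s-dec}. In Section~\ref{s-signs} we construct the perturbations and prove Theorems~B and~C. Theorem~A is proved in Section~\ref{s-psl}.

\section{Preliminaries}\label{s-prel}

The letters $C,c$ denote positive universal constants which may change from line to line. We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix, $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm, and $\|T\|_{S_r}$ for the $\ell_r$-norm of the singular values of $T$. Let $\Sym$ be the space of real symmetric $N\times N$ matrices with the inner product $\langle X,Y\rangle=\tr XY$. Lipschitz constants of maps into $\Sym$ refer to $\|\cdot\|_\HS$. For $a,b\in\R^N$ put $a\odot b:=(ab^t+ba^t)/2$.

The entrywise product is denoted by $\circ$, and $f[B]$ is obtained by applying a function $f$ to every entry of $B$. For $A,B\in\Sym$ we have Schur's inequalities
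\begin{equation}\label{schur}
\|A\circ B\|\le\|A\|\,\|B\|;\qquad \|A\circ B\|\le\max_tA_{tt}\,\|B\|\;\mbox{ if }A\succeq0.
\end{equation}

Throughout, $g$ and $g'$ are standard Gaussian vectors in $\R^N$, independent of each other and of all variables introduced before them. Let $\Phi$ be a convex function of polynomial growth on a finite-dimensional space. If $G_1,G_2$ are centered Gaussian vectors, then Jensen's inequality gives
\begin{equation}\label{comp}
\E\Phi(G_1)\le\E\Phi(G_2)\quad\mbox{whenever }{\rm cov}\,G_1\preceq{\rm cov}\,G_2.
\end{equation}
We shall use the Poincar\'e inequality ${\rm Var}f(g)\le\E\|\nabla f(g)\|^2$, and the Maurey--Pisier inequality \cite[Theorem~2.2]{Pi}: for a Lipschitz map $F$ with differential $DF$,
\begin{equation}\label{pisier}
\E\Phi\bigl(F(g)-\E F(g)\bigr)\le\E\Phi\bigl(\tfrac\pi2DF(g)g'\bigr).
\end{equation}
The non-commutative Khintchine inequality \cite{LP} states that a matrix $T$ with centered jointly Gaussian entries satisfies, for every even $r$,
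\begin{equation}\label{nck}
\E\|T\|_{S_r}^r\le C_r\bigl(\tr(\E TT^t)^{r/2}+\tr(\E T^tT)^{r/2}\bigr).
\end{equation}
Finally, let $\xi$ be a bounded random vector with independent centered coordinates, let $\xi'$ be its independent copy, and let $\Psi$ be a seminorm on $\Sym$ vanishing on diagonal matrices. Symmetrization and decoupling (see \cite[Chapter~8]{FR}) give
\begin{equation}\label{symm}
\E\Phi(\xi)\le\E\Phi(\sqrt{2\pi}\,\xi\circ g),\qquad \E\Psi(\xi\xi^t)\le4\,\E\Psi(\xi\odot\xi').
\end{equation}

\section{Decomposition theorems for random matrices}\label{s-dec}

Here we split certain random matrices into a part which satisfies all the constraints and a part of small operator norm. The constraints are described by the following notion.

\begin{defi}
An orthonormal family $(H_\alpha)$ in $\Sym$, in which every index has an integer level $j(\alpha)\ge0$, is admissible if
\begin{itemize}
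\item $H_\alpha$ has zero diagonal and at most two non-zero entries in each row, all of modulus at most $2\sqrt{2^{j(\alpha)}/N}$;
\item for each $j$, at most $5\cdot2^jN$ indices have level $j$.
\end{itemize}
\end{defi}

Fix an admissible family; no constant below depends on it. For an index of level $j$ and $a\in\R^N$ we have
\begin{equation}\label{Hbounds}
\|H_\alpha\|\le4\sqrt{2^j/N},\quad\|H_\alpha a\|_\infty\le4\sqrt{2^j/N}\,\|a\|_\infty,\quad\|H_\alpha a\|^2\le2\|a\|_\infty^2.
\end{equation}
We call the numbers $\langle X,H_\alpha\rangle$ the {\it coefficients} of $X\in\Sym$. For $\beta\in(0,1]$ define
$$[X]:=\max_\alpha2^{-j(\alpha)/4}|\langle X,H_\alpha\rangle|,\qquad
[X]_\beta:=\min_{W\in\Sym}\bigl([X-W]+\beta^{-1}\|W\|\bigr).$$
Both are seminorms depending only on the coefficients. In particular, they ignore the diagonal. Also, $[X]_\beta\le[X]\le\|X\|_\HS$.

The main point of the next theorem is that it contains no logarithm of $N$.

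\begin{theor}\label{trunc}
Let $X:\R^N\to\Sym$ be odd and $L$-Lipschitz. Then for any $\beta\in(0,1]$
$$\E[X(g)]_\beta\le C\beta^{-1/3}L\Bigl(\frac{\E\|X(g)\|_\HS^2}{L^2N}\Bigr)^{1/12}.$$
\end{theor}

\begin{proof}
We may assume $L=1$. Since $X$ is centered, the Poincar\'e inequality gives $s_0:=\E\|X\|_\HS^2\le N$.

Suppose that $\E\|X\|_\HS^2\le s$ with $1/N\le s\le N$, and set $\theta:=C_0\beta^{-1/3}(s/N)^{1/12}$ for a large constant $C_0$. We shall construct an odd $1$-Lipschitz map $X'$ such that
\begin{equation}\label{substep}
[X-X']_\beta\le2\theta\;\mbox{ everywhere},\qquad\E\|X'\|_\HS^2\le s/2.
\end{equation}
Let $\phi_\lambda(t):={\rm sign}(t)\max(0,|t|-\lambda)$ and $\theta_\alpha:=2^{j(\alpha)/4}\theta$. The violations are recorded in the matrix
$$Y:=\sum_\alpha\phi_{\theta_\alpha}\bigl(\langle X,H_\alpha\rangle\bigr)H_\alpha.$$
This map is odd and $1$-Lipschitz, and $[X-Y]\le\theta$. Call $\alpha$ {\it bad} at the point $g$ if $|\langle X(g),H_\alpha\rangle|\ge\theta_\alpha$. The other coefficients of $Y$ vanish near $g$. Hence $DY(g)$, where it exists, is a contraction with values in the span of the bad $H_\alpha$. Given $g$, the covariance of $DY(g)g'$ is therefore dominated by the orthogonal projection onto this span. By \eqref{pisier}, \eqref{comp} and \eqref{nck},
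$$\E\,\tr Y^4\le C\,\E\Bigl\|\sum_{\alpha\;{\rm bad}}H_\alpha^2\Bigr\|_\HS^2.$$
For a bad index, \eqref{Hbounds} gives
$$\|H_\alpha^2\|_\HS\le\|H_\alpha\|\le\frac{4\cdot2^{j(\alpha)/2}}{\sqrt N}\le\frac{4\langle X,H_\alpha\rangle^2}{\theta^2\sqrt N}.$$
Moreover, $\E\|X\|_\HS^4\le s^2+4s$ by the Poincar\'e inequality applied to $\|X\|_\HS^2$. Consequently,
$$\E\,\tr Y^4\le\frac{C(s^2+4s)}{\theta^4N}.$$

Now let $X'$ be obtained by applying $\phi_{\beta\theta}$ to the eigenvalues of $Y$. Thus $Y-X'$ is the point nearest to $Y$ in the convex set $\{W:\|W\|\le\beta\theta\}$. It follows that $X'$ is odd and $1$-Lipschitz, and that $[X-X']_\beta\le2\theta$. Further,
$$\E\|X'\|_\HS^2\le\frac{\E\,\tr Y^4}{\beta^2\theta^2}\le\frac{Cs}{C_0^6}\cdot\frac{(s+4)/N}{\sqrt{s/N}}\le\frac{5Cs}{C_0^6}.$$
This proves \eqref{substep}.

We apply \eqref{substep} with $s=s_0,s_0/2,\dots$ as long as $s\ge1/N$. The numbers $\theta$ form a geometric progression with sum at most $C\beta^{-1/3}(s_0/N)^{1/12}$. When $s<1/N$, the remaining map has expected seminorm at most $\sqrt s\le(s/N)^{1/4}\le(s_0/N)^{1/12}$.
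\end{proof}

We want to apply the theorem to $a\odot g$. The coefficients of this matrix need not have a bounded Lipschitz constant, so we measure them in a Schatten norm. For $a\in\R^N$ define $T_j(a):\R^N\to\Sym$ and a seminorm $\nu$ by
$$T_j(a)b:=\sum_{j(\alpha)=j}\langle H_\alpha a,b\rangle H_\alpha,\qquad\nu(a):=\sum_{j\ge0}4^{-j}N^{-1/24}\|T_j(a)\|_{S_{24}}.$$

\begin{lemma}\label{nu}
We have $\E\,\nu(g)^2\le C$.
\end{lemma}

\begin{proof}
Identify $T_j(g)$ with the matrix $T$ whose rows are $H_\alpha g$, $j(\alpha)=j$. Then $\E TT^t$ is an identity matrix of order at most $5\cdot2^jN$, while $\E T^tT=\sum H_\alpha^2$ has norm at most $80\cdot4^j$. By \eqref{nck}, $(\E\|T\|_{S_{24}}^{24})^{1/24}\le C2^jN^{1/24}$. It remains to sum over $j$.
\end{proof}

\begin{prop}\label{bilinear}
Let $\|a\|_\infty\le2$ and $\beta,p\in(0,1]$. Let $G$ be a centered Gaussian vector whose covariance $\Sigma$ satisfies $\|\Sigma\|\le1$ and $\tr\Sigma\le pN$. Then
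\begin{equation}\label{general}
\E[a\odot G]_\beta\le C\beta^{-1/3}p^c\bigl(1+\nu(a)^2\bigr).
\end{equation}
If $\Sigma$ is diagonal, then also
\begin{equation}\label{diagonal}
\E[a\odot G]_\beta\le Cp^{1/8}\sqrt{\ln(e/\beta)}+C\beta\bigl(1+\nu(a)^2\bigr).
\end{equation}
\end{prop}

\begin{proof}
The matrices $a\odot G$ and $\sum_jT_j(a)G$ have the same coefficients, so it is enough to bound the sum of the numbers $E_j:=\E[T_j(a)G]_\beta$. Fix $j$ and put $T:=T_j(a)\Sigma^{1/2}$ and $\rho:=4^j\nu(a)$. Then $E_j=\E[Tg]_\beta$, and at most $N(\rho/t)^{24}$ singular values of $T$ exceed $t$.

For $L\ge1$, let $\Pi$ and $\Pi_k$ ($k\ge0$) be the spectral projections of $(T^tT)^{1/2}$ corresponding to $[0,L]$ and $(2^kL,2^{k+1}L]$. Theorem~\ref{trunc} gives
$$\E[T\Pi_kg]_\beta\le C\beta^{-1/3}\,2^kL\,(\rho/2^kL)^2.$$
Hence the $L$-Lipschitz map $X:=T\Pi g$ satisfies
\begin{equation}\label{split}
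E_j\le\E[X]_\beta+C\beta^{-1/3}\rho^2/L.
\end{equation}

The coefficients of $X$ of level $j$ are centered Gaussian variables with variances at most $\sigma_j^2:=\max_{j(\alpha)=j}\langle\Sigma H_\alpha a,H_\alpha a\rangle\le8$, and the other coefficients vanish. For $\lambda>0$, let $Y:=\sum_\alpha\phi_{\lambda\sigma_j}(\langle X,H_\alpha\rangle)H_\alpha$. Then $Y$ is odd and $L$-Lipschitz, $[X-Y]\le2^{-j/4}\lambda\sigma_j$, and $\E\|Y\|_\HS^2\le C2^jNe^{-\lambda^2/2}$. By Theorem~\ref{trunc},
$$\E[X]_\beta\le2^{-j/4}\lambda\sigma_j+C\beta^{-1/3}L\bigl(2^je^{-\lambda^2/2}\bigr)^{1/12}.$$
Taking $L:=32^j\beta^{-2}$ and $\lambda$ a large multiple of $\sqrt{j+\ln(e/\beta)}$, we obtain
\begin{equation}\label{Ej}
E_j\le C2^{-j/4}\sigma_j\sqrt{j+\ln(e/\beta)}+C2^{-j}\beta\bigl(1+\nu(a)^2\bigr).
\end{equation}
If $\Sigma$ is diagonal, then \eqref{Hbounds} gives $\sigma_j^2\le C\min(1,2^jp)\le C(2^jp)^{1/4}$. Summing \eqref{Ej}, we get \eqref{diagonal}.

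In the general case, since $T_j(a)$ has rank at most $N$,
$$\E\|X\|_\HS^2\le\|T_j(a)\|_{S_4}^2\|\Sigma\|_\HS\le N\rho^2\sqrt p.$$
Take $L:=p^{-1/48}$ in \eqref{split} and apply Theorem~\ref{trunc} directly to $X$. This gives $E_j\le C\beta^{-1/3}p^{1/48}(1+\rho^2)$. Together with \eqref{Ej}, it implies
$$E_j\le C\beta^{-1/3}\bigl(1+\nu(a)^2\bigr)\min\bigl(2^{-j/8},16^jp^{1/48}\bigr),$$
and \eqref{general} follows by summation.
\end{proof}

\section{Applications to sign vectors}\label{s-signs}

We first construct a random sign vector with prescribed pair correlations, and estimate the fluctuations of its square.

\begin{lemma}\label{perturb}
Let $\tau\in(0,1]$, let $\|y\|_\infty\le1-\tau$, and let $\Sigma\succeq0$ have unit diagonal. Put
$$p:=1-\|y\|^2/N,\qquad\Lambda:=1+\nu(y)+\tau\|\Sigma\|^{1/2}.$$
There is a random $x\in\{-1,1\}^N$ such that $\E\,\nu(x-y)\le C(1+\tau\|\Sigma\|^{1/2})$,
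\begin{equation}\label{mean}
\E x_sx_t=y_sy_t+e^{-1}\tau^2\sinh\Sigma_{st}\qquad(s\ne t),
\end{equation}
and, for every $\beta\in(0,1]$, the matrix $D:=xx^t-\E xx^t$ satisfies
\begin{equation}\label{noise}
\E[D]_\beta\le Cp^{1/8}\sqrt{\ln(e/\beta)}+C\Lambda^2\beta+C\Lambda^3\beta^{-1/3}\tau^c.
\end{equation}
If $\|\Sigma\|\le2$, the last term in \eqref{noise} can be omitted.
\end{lemma}

\begin{proof}
Let $G,G'$ be independent centered Gaussian vectors with covariance $\Sigma$, and set $z:=y+\tau\sin[G]\in[-1,1]^N$. Given $G$, let $x$ have independent coordinates $\pm1$ with mean $z$, and put $\xi:=x-z$. Formula \eqref{mean} follows from
$$2\,\E\sin G_s\sin G_t=\E\cos(G_s-G_t)-\E\cos(G_s+G_t)=2e^{-1}\sinh\Sigma_{st}.$$

Given $G$, the vector $G_1:=\tau\cos[G]\circ G'$ is Gaussian, and its covariance has norm at most $\tau^2\|\Sigma\|$ and trace at most $\tau^2N$. By \eqref{pisier}, \eqref{comp} and Lemma~\ref{nu}, we get $\E\,\nu(z-y)^2\le C\tau^2\|\Sigma\|$. Since $\|\xi\|_\infty\le2$, the same argument with \eqref{symm} in place of \eqref{pisier} gives $\E\,\nu(\xi)^2\le C$. This proves the bound on $\E\,\nu(x-y)$, and shows that $\E\,\nu(z)^2\le C\Lambda^2$.

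Outside the diagonal,
$$D=(zz^t-\E zz^t)+2z\odot\xi+\xi\xi^t.$$
By \eqref{pisier}, the first summand contributes at most $\pi\,\E[z\odot G_1]_\beta$. Applying \eqref{general} to $G_1/\Lambda$ conditionally on $G$, we bound this by the last term of \eqref{noise}. If $\|\Sigma\|\le2$, we instead replace $G_1$ with $\sqrt2\,\tau g$ by \eqref{comp} and use \eqref{diagonal}. Since $\tau^2\le p$, the result is bounded by the first two terms of \eqref{noise}.

Let $\xi'$ be a conditionally independent copy of $\xi$ given $G$. By \eqref{symm}, the other two summands contribute at most
$$C\,\E[z\odot(\xi'\circ g)]_\beta+C\,\E[\xi\odot(\xi'\circ g)]_\beta.$$
Given $G,\xi,\xi'$, the vector $\xi'\circ g/2$ has diagonal covariance of norm at most one and trace $\|\xi'\|^2/4$. Further, $\E\|\xi'\|^2=N-\E\|z\|^2\le pN$. An application of \eqref{diagonal} and Jensen's inequality completes the proof.
\end{proof}

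The next proposition is the correction procedure. It shows that an error of small operator norm can be removed, however large its coefficients are.

\begin{prop}\label{repair}
There is a universal $\tau_0>0$ with the following property. Let $0<\tau\le\tau_0$, and let $x\in\{-1,1\}^N$ and $W\in\Sym$ satisfy
\begin{equation}\label{state}
\nu(x)\le\tau^{-1/2},\qquad\|W\|\le\tau^2/20.
\end{equation}
Then there is $\tilde x\in\{-1,1\}^N$ with $[\tilde x\tilde x^t]\le[xx^t-W]+C\tau^{1/10}$.
\end{prop}

\begin{proof}
{\it One step.} We construct $x'$ and $W'$ which satisfy \eqref{state} with $\tau/2$ in place of $\tau$, and such that
\begin{equation}\label{step}
[x'x'^t-W']\le[xx^t-W]+\tau^{1/10}.
\end{equation}
Let $W_0$ be the off-diagonal part of $W$, so that $\|W_0\|\le\tau^2/10$, and put
$$B:=-e(1-\tau)^2\tau^{-2}W_0,\qquad\Sigma:=\Id+{\rm arsinh}[B].$$
The Taylor coefficients of ${\rm arsinh}$ have modulus at most one and $\|B\|\le e/10$. Hence $\|\Sigma-\Id\|<1$ by \eqref{schur}. Thus $\Sigma$ is positive definite, has unit diagonal, and $\|\Sigma\|\le2$.

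Let $x'$ and $D$ be given by Lemma~\ref{perturb} with $y:=(1-\tau)x$. By \eqref{mean}, outside the diagonal we have
\begin{equation}\label{cancel}
x'x'^t=(1-\tau)^2(xx^t-W)+D.
\end{equation}
Here $p\le2\tau$ and $\Lambda\le C\tau^{-1/2}$. For $\beta:=\tau^2/80$ and $\tau_0$ small enough,
$$\E[D]_\beta\le C\tau^{1/8}\sqrt{\ln(1/\tau)}+C\tau\le\tau^{1/10}/4.$$
By Markov's inequality, there is a realization with $[D]_\beta\le\tau^{1/10}$ and $\nu(x'-y)\le C$. For this realization $\nu(x')\le\tau^{-1/2}+C\le(\tau/2)^{-1/2}$, and there is $W'$ with $\|W'\|\le\beta=(\tau/2)^2/20$ and $[D-W']\le\tau^{1/10}$. Now \eqref{step} follows from \eqref{cancel}.

{\it Iteration.} After $k$ steps we have a sign vector $x^{(k)}$ and a matrix $W^{(k)}$ with $\|W^{(k)}\|\le4^{-k}$ and
$$[x^{(k)}(x^{(k)})^t-W^{(k)}]\le[xx^t-W]+\sum_{i\ge0}(2^{-i}\tau)^{1/10}.$$
It remains to take $k$ so large that $[W^{(k)}]\le\sqrt N\,4^{-k}\le\tau^{1/10}$.
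\end{proof}

\begin{proof}[Proof of Theorem~C]
{\it The admissible family.} Each graph has at most $N$ edges. Split its ordered list of edges into two intervals whose lengths differ by at most one, and continue recursively down to single edges. With every interval $J$ of length at least two so obtained, associate a unit vector $h_J$ supported on $J$, constant on both halves, and with zero sum. Together with the normalized constant, which we associate with the whole list, these vectors form an orthonormal (Haar) basis, and $\|h_J\|_\infty\le\sqrt{2/|J|}$.

To a basis vector $h$ associated with $J$, assign the matrix with entries $h(\{s,t\})/\sqrt2$ on the edges of the graph and zeros elsewhere. Give it the level $\lfloor\log_2(N/|J|)\rfloor$. As the graphs are edge-disjoint, all these matrices are orthonormal. Each half of $J$ has length at most $2|J|/3$, so an edge belongs to at most two intervals of any given level. Each graph therefore contributes at most $4\cdot2^j+1$ matrices of level $j$, and the family is admissible.

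Let $I$ be an initial segment of one of the lists. Its indicator is orthogonal to a basis vector associated with $J$ unless $J$ contains the last edge of $I$, in which case the inner product is at most $\sqrt{|J|}$ in modulus. The lengths of these $J$ decrease geometrically. Hence, for any $X\in\Sym$,
\begin{equation}\label{prefix}
\Bigl|\sum_{\{s,t\}\in I}X_{st}\Bigr|\le2[X]\sum_J(N/|J|)^{1/4}\sqrt{|J|}\le C\sqrt N\,[X].
\end{equation}

{\it The sign vector.} Apply Lemma~\ref{perturb} with $y=0$, $\tau=1$ and $\Sigma=\Id$, so that $\E xx^t=\Id$. For a universal $C_1$ and any $\beta\in(0,1]$, Markov's inequality gives a sign vector $x$ with
$$\nu(x)\le C_1,\qquad[xx^t]_\beta\le C_1\sqrt{\ln(e/\beta)}.$$
Put $\tau:=\min(\tau_0,C_1^{-2})$ and fix a universal $\beta$ with $C_1\beta\sqrt{\ln(e/\beta)}\le\tau^2/20$. Proposition~\ref{repair} now yields $\tilde x$ with $[\tilde x\tilde x^t]\le C$. Every set of consecutive edges is a difference of two initial segments, so \eqref{prefix} finishes the proof.
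\end{proof}

\begin{proof}[Proof of Theorem~B]
Apply Theorem~C to the $N-1$ graphs with edges $\{t,t+u\}$, $1\le t\le N-u$, ordered by $t$.
\end{proof}

\section{The peak sidelobe level}\label{s-psl}

The cost of Proposition~\ref{repair} tends to zero with $\tau$. To prove Theorem~A, we therefore need only a better starting point. We take a vector which is close to a sign vector and has an almost flat Fourier transform, and fill the gaps in its spectrum with a weak random noise. This cancels the autocorrelations in expectation, up to an error of small operator norm. The fluctuations are then controlled by Lemma~\ref{perturb}.

\subsection{Auxiliary facts}

Write $\ee(t):=\exp(2\pi it)$, $\T:=\R/\Z$ and $\hat v(\omega):=\sum_tv_t\ee(-t\omega)$. By a {\it cutoff} we mean a smooth function $\chi:\R\to[0,1]$ with compact support in $(-1/2,1/2)$. For a fixed cutoff let
$$I_\lambda(s):=\int\chi(t)\,\ee(\lambda t^2/2-st)\,dt.$$

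\begin{lemma}\label{phase}
As $|\lambda|\to\infty$, we have $\sup_s|I_\lambda(s)|\le(1+o(1))|\lambda|^{-1/2}$. Moreover, for every $r\ge1$ we have $|I_\lambda(s)|\le C(\chi,r)|s|^{-r}$ whenever $|s|\ge|\lambda|/2$.
\end{lemma}

\begin{proof}
Fourier inversion and the Fresnel integral give
$$|\lambda|^{1/2}|I_\lambda(s)|=\Bigl|\int\hat\chi(t)\,\ee\Bigl(\frac{st}\lambda-\frac{t^2}{2\lambda}\Bigr)dt\Bigr|=\chi(s/\lambda)+O(1/|\lambda|).$$
If $|s|\ge|\lambda|/2$, then $|\lambda t-s|\ge c(\chi)|s|$ on the support of $\chi$, and the second bound follows by repeated integration by parts.
\end{proof}

We also use Kahn's form of the Frankl--R\"odl--Pippenger theorem.

\begin{theor}[\cite{Ka}]\label{kahn}
For every $r\ge2$ and $\gamma>0$ there is $\kappa>0$ such that the following holds. Suppose the edges of an $r$-uniform hypergraph carry non-negative weights. Assume that the edges containing any one vertex have total weight at most $1$, and those containing any two distinct vertices have total weight at most $\kappa$. Then there is a matching whose size is at least $1-\gamma$ times the total weight.
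\end{theor}

\subsection{Proof of Theorem~A}

The starting vector is provided by the next lemma, whose origin was discussed in the introduction. Its proof is postponed to the last subsection.

\begin{lemma}\label{flat}
For every $\eta>0$ and all sufficiently large $n$, there is $v\in[-1,1]^n$ such that $\|v\|^2\ge(1-\eta)n$ and $\max|\hat v|^2\le(1+\eta)n$.
\end{lemma}

\begin{proof}[Proof of Theorem~A]
For $1\le u<N$, let $H_u$ have entries $(2(N-u))^{-1/2}$ at the positions $|s-t|=u$ and zeros elsewhere, and give it the level $\lfloor\log_2(N/(N-u))\rfloor$. This family is admissible, and for the corresponding seminorm
\begin{equation}\label{psl}
|A_u(x)|=\sqrt{(N-u)/2}\;|\langle xx^t,H_u\rangle|\le\sqrt N\,[xx^t].
\end{equation}
We choose a small $\delta>0$, then $\eta>0$ small in terms of $\delta$, and finally let $N$ be large in terms of both. Set $M:=\lceil\delta N\rceil$ and $n:=N-M$. Take $v$ from Lemma~\ref{flat} and extend it by zeros to a vector in $\R^N$.

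{\it Filling the spectrum.} By the Fej\'er--Riesz theorem, there is $d\in\R^n$ with $|\hat d|^2=(1+\eta)n-|\hat v|^2$. Let $d^{(1)},\dots,d^{(M)}\in\R^N$ be the translates of $d$ by $1,\dots,M$, and put
$$\Gamma:=\frac1M\sum_{k=1}^Md^{(k)}(d^{(k)})^t.$$
We have $A_u(d^{(k)})=-A_u(v)$ for all $u\ge1$, as well as $\|d\|^2\le2\eta N$ and $\max|\hat d|^2\le2N$. Therefore
\begin{equation}\label{gamma}
[vv^t+\Gamma]=0,\qquad\max_t\Gamma_{tt}\le\frac{\|d\|^2}M\le\frac{2\eta}\delta,\qquad\|\Gamma\|\le\frac{\max|\hat d|^2}M\le\frac2\delta.
\end{equation}
Set $\tau:=\eta^{1/4}$, $y:=(1-\tau)v$ and $B:=e(1-\tau)^2\tau^{-2}\Gamma$. The diagonal entries of $B$ are at most $b:=6\sqrt\eta/\delta\le1$. Let $\Sigma\succeq0$ be obtained from $B$ by raising all of them to one, and let $x$ and $D$ be given by Lemma~\ref{perturb}. Outside the diagonal,
\begin{equation}\label{start}
xx^t=(1-\tau)^2(vv^t+\Gamma)+R+D,\qquad R:=e^{-1}\tau^2\bigl(\sinh[B]-B\bigr).
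\end{equation}
By the second inequality in \eqref{schur}, the $k$-th entrywise power of $B$ has norm at most $b^{k-1}\|B\|$. Hence $\|R\|\le b^2\|\Gamma\|\le\delta^5$.

{\it The fluctuations.} For any $a\in\R^N$, Parseval's identity gives
$$\sum_{j(u)=j}\langle H_uy,a\rangle^2\le\frac{2^j}N\sum_{u\ge1}\Bigl(\sum_t(y_{t+u}+y_{t-u})a_t\Bigr)^2\le\frac{2^{j+1}}N\max|\hat y|^2\,\|a\|^2.$$
Thus $\|T_j(y)\|\le C2^{j/2}$ and $\nu(y)\le C$. By \eqref{gamma}, $\tau^2\|\Sigma\|\le C/\delta$. The parameters in Lemma~\ref{perturb} therefore satisfy $\Lambda\le C\delta^{-1/2}$ and $p\le3\delta$. With $\beta:=\delta^5$, we get
$$\E[D]_\beta\le C\delta^{1/8}\sqrt{\ln(1/\delta)}+C\delta^4+C\delta^{-4}\eta^{c/4}\le\delta^{1/10}/4.$$
Fix a realization with $[D]_\beta\le\delta^{1/10}$ and $\nu(x)\le C\delta^{-1/2}\le\delta^{-1}$. By \eqref{gamma} and \eqref{start}, there is $W$ such that
$$\|W\|\le2\delta^5\le\delta^4/20,\qquad[xx^t-W]\le\delta^{1/10}.$$

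{\it The correction.} Proposition~\ref{repair}, applied with the parameter $\delta^2$, gives a sign vector $\tilde x$ with $[\tilde x\tilde x^t]\le C\delta^{1/10}$. Since $\delta$ can be arbitrarily small, the theorem follows from \eqref{psl}.
\end{proof}

\subsection{Proof of Lemma~\ref{flat}}

The vector $v$ will be obtained by sampling a trigonometric polynomial in many variables along pieces of parabolas. On each piece, every frequency of the polynomial sweeps an arc of $\T$. The first lemma below controls the height of $|\hat v|$ over these arcs, and the second makes the arcs disjoint. Call a finite set $\B\subset\Z^m$ with $|\B|\ge2$ {\it separated} if any two of its elements are linearly independent.

\begin{lemma}\label{heights}
For any $\gamma>0$ there are a separated set $\B\subset\Z^m$, a vector $\zeta\in\R^m$ and a trigonometric polynomial $F:\T^m\to[-1,1]$ with spectrum in $\B\cup(-\B)$, such that $\int F^2\ge1-\gamma$ and the numbers $w_b:=|\langle b,\zeta\rangle|$ are positive and satisfy
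$$|\hat F(b)|^2\le w_b\quad(b\in\B),\qquad2\sum_{b\in\B}w_b<1.$$
\end{lemma}

\begin{proof}
Let $\delta$ be a small multiple of $\min(\gamma,1)$. Define polynomials $P_k$ on $\T^k$ by $P_0:=0$ and
$$P_k:=P_{k-1}+\tfrac12(1-P_{k-1}^2)\cos2\pi y_k.$$
Then $|P_k|\le1$ and $\int P_k^2\ge\int P_{k-1}^2+\frac18(1-\int P_{k-1}^2)^2$. So we can fix $k\ge2$ for which $P:=P_k$ satisfies $\int P^2\ge1-\delta$. Every frequency of $P$ is non-zero, and its last non-zero coordinate is $\pm1$. Thus the spectrum of $P$ is $\A\cup(-\A)$ for a separated set $\A$.

For each $a\in\A$ choose $u_a\perp a$ which is not orthogonal to any other element of $\A$. For $\lambda_a>0$ put $\zeta_a:=u_a+t\lambda_aa/\|a\|^2$. As $t\downarrow0$,
$$t^{-1}\prod_{a'\in\A}|\langle a,\zeta_{a'}\rangle|\longrightarrow\lambda_a\prod_{a'\ne a}|\langle a,u_{a'}\rangle|.$$
Choose $\lambda_a$ so that the limit equals $|\hat P(a)|^2$. Taking $t$ small and dividing one of the vectors by $t$, we obtain $\zeta_0,\dots,\zeta_d$, where $d=|\A|-1$, with
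\begin{equation}\label{products}
1-\delta\le|\hat P(a)|^{-2}\prod_{i=0}^d|\langle a,\zeta_i\rangle|\le1+\delta\qquad(a\in\A).
\end{equation}

Take a cutoff with $(\int\chi^2)^d\ge1-\delta$. For large $T$, consider
$$F_T(y,s):=P\Bigl(y+\frac T2\sum_{i=1}^ds_i^2\zeta_i\Bigr)\prod_{i=1}^d\chi(s_i),\qquad y\in\T^k,\;s\in[-\tfrac12,\tfrac12]^d.$$
This is a smooth function on $\T^{k+d}$ with $|F_T|\le1$ and $\int F_T^2\ge(1-\delta)^2$. Its Fourier coefficient at $(a,l)$ is $\hat P(a)\prod_{i=1}^dI_{T\langle a,\zeta_i\rangle}(l_i)$. The set
$$\B:=\bigl\{(a,l)\in\A\times\Z^d:\;|l_i|\le T|\langle a,\zeta_i\rangle|/2\mbox{ for }1\le i\le d\bigr\}$$
is separated. Let $F$ be the part of the Fourier series of $F_T$ over $\B\cup(-\B)$. By the second bound of Lemma~\ref{phase} with $r$ large, $F-F_T\to0$ uniformly as $T\to\infty$.

Put $\zeta:=(T^{-d}\zeta_0,0)$. The first bound of Lemma~\ref{phase} and \eqref{products} give $|\hat F(b)|^2\le(1+2\delta)w_b$ for large $T$. Each $a\in\A$ occurs in $(1+o(1))T^d\prod_{i=1}^d|\langle a,\zeta_i\rangle|$ elements of $\B$, so
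$$2\sum_{b\in\B}w_b\le(1+2\delta)\cdot2\sum_{a\in\A}|\hat P(a)|^2\le1+2\delta.$$
It remains to multiply both $F$ and $\zeta$ by $1-2\delta$.
\end{proof}

\begin{lemma}\label{packing}
Let $\B\subset\Z^m$ be separated, and let $w_b>0$ satisfy $2\sum_{b\in\B}w_b<1$. Then there are $H\ge1$ and $\theta_1,\dots,\theta_H\in\R^m$ such that the $2H|\B|$ open arcs of $\T$ with centers $\pm\langle b,\theta_h\rangle$ and lengths $w_b/H$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Let $r:=|\B|$. Choose odd positive integers $\ell_b$ with sum $\ell$, and an integer $K>3$, such that $(1-3/K)\ell_b/\ell>2w_b$ for all $b$. Split $\Z/\ell\Z$ into intervals of lengths $\ell_b$, with midpoints $\rho_b$. Let $q$ be a prime so large that any two elements of $\B$ are independent over $\F_q$. All asymptotic notation refers to $q\to\infty$.

Cut $\{1,\dots,(q-1)/2\}$ into {\it cells} of $K\ell$ consecutive integers, ignoring the remainder. Give each cell an independent uniform shift $s\in\Z/\ell\Z$. An integer $x$ of the cell has {\it type} $b$ if $x+s\equiv\rho_b$. In this case $-x\in\F_q$ is also given type $b$, and the interval of $\ell_b$ integers centered at $x$ is called the {\it slot} of $x$. Each type occurs $K$ times in a cell. The slots of one cell are disjoint, and at most two of them are not contained in the cell.

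For $x\in\F_q$, let $Z_b(x)$ be the proportion, among all $\theta\in\F_q^m$ with $\langle b,\theta\rangle=x$, of those for which $\langle b',\theta\rangle$ has type $b'$ for every $b'\ne b$. Choose $x$ uniformly, and then $\theta,\theta'$ independently and uniformly in this hyperplane. The $2(r-1)$ values $\langle b',\theta\rangle$, $\langle b',\theta'\rangle$ are uniform and pairwise independent. Hence with probability $1-O(1/q)$ they lie, up to sign, in distinct cells. It follows that the first two moments of $\ell^{r-1}Z_b(x)$, over $x$ and the shifts, are $1+O(1/q)$. We can therefore fix the shifts so that
\begin{equation}\label{regular}
\sum_{b\in\B}\sum_{x\in\F_q}\bigl|\ell^{r-1}Z_b(x)-1\bigr|=o(q).
\end{equation}

Consider the hypergraph whose vertices are the slots. Every $\theta$ such that $\langle b,\theta\rangle$ has type $b$ for all $b$ defines an edge of $r$ slots, and contributes $\ell^{r-1}q^{1-m}/2$ to the weight of that edge. The total weight at the slot of an integer $x$ of type $b$ is $\ell^{r-1}Z_b(x)$, and the total weight at any pair of slots is $O(1/q)$. By \eqref{regular}, the total weight of all edges is $(1+o(1))q/(2\ell)$. Also by \eqref{regular}, we can bring all vertex weights down to at most one at a total loss of $o(q)$.

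Theorem~\ref{kahn} gives a matching of size $(1-o(1))q/(2\ell)$. Discard its edges which use a slot not contained in its cell. There remain $H\ge(1-3/K)q/(2\ell)$ edges, and all their slots are disjoint. Let $\theta_h$ be integer representatives of the corresponding vectors, divided by $q$. The open arcs with centers $\pm\langle b,\theta_h\rangle$ and lengths $\ell_b/q$ are disjoint, and $w_b/H<\ell_b/q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{flat}]
Take $F,\B,\zeta$ from Lemma~\ref{heights} with $\gamma=\eta/3$, take $\theta_1,\dots,\theta_H$ from Lemma~\ref{packing}, and fix a cutoff with $\int\chi^2\ge1-\eta/3$. These data stay fixed as $n\to\infty$. Put $M:=n/H$, $t_h:=(h-\frac12)M$, and
$$v_t:=\sum_{h=1}^H\chi\Bigl(\frac{t-t_h}M\Bigr)F\Bigl(t\theta_h+\frac{(t-t_h)^2}{2n}\zeta\Bigr),\qquad t\in\Z.$$
The summands have disjoint supports in $(0,n)$, so $v\in[-1,1]^n$.

Expanding $F$, write $v=\sum v^{b,h}$ with $b\in\B\cup(-\B)$ and $h\le H$. By the Poisson summation formula,
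$$|\widehat{v^{b,h}}(\omega)|\le|\hat F(b)|\,M\sum_{k\in\Z}\bigl|I_\lambda\bigl(M(\omega+k-\langle b,\theta_h\rangle)\bigr)\bigr|,\qquad\lambda:=\frac{\langle b,\zeta\rangle M^2}n.$$
By Lemma~\ref{phase}, this is $O(1)$ outside the open arc with center $\langle b,\theta_h\rangle$ and length $|\lambda|/M=w_b/H$. On the arc it is at most
$$(1+o(1))\sqrt{w_b}\,M|\lambda|^{-1/2}=(1+o(1))\sqrt n.$$
Since the arcs are disjoint, $\max|\hat v|\le(1+o(1))\sqrt n$.

The same bounds and Parseval's identity show that distinct vectors $v^{b,h}$ have inner product $O(\sqrt n)$. Finally, $\|v^{b,h}\|^2=|\hat F(b)|^2M\int\chi^2+o(n)$. Therefore
$$\|v\|^2=n\int F^2\int\chi^2+o(n)\ge(1-\eta)n$$
for all large $n$.
\end{proof}

\end{document}
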